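\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\vel}{{\mathrm v}}
\renewcommand{\l}{\lambda}

\begin{document}

\title[Sharp well-posedness for wave systems]
{Sharp local well-posedness for quasilinear\\ wave systems with several metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Sobolev threshold for local well-posedness of systems of
quasilinear wave equations in which each component has its own metric. It is
$11/6$ in two space dimensions, $13/6$ in three, and $(n+1)/2$ in dimension
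$n\ge4$. In dimensions two and three the theorem of Smith and Tataru therefore
does not extend to such systems, and the full loss of derivatives associated
with Lipschitz metrics occurs for actual solutions. In higher dimensions we
remove this loss.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, and consider for $u=(u^1,\dots,u^M):\R^{1+n}\to\R^M$ the system
\begin{equation}\label{system}
  \Box_I(u)\,u^I=q_I(u)(\partial u,\partial u)\,,\qquad I=1,\dots,M\,,
\end{equation}
where $\partial=(\partial_t,\nabla)$, the $q_I(p)$ are quadratic forms, and
$$
  \Box_I(p)=\partial_t^2+2b_I^j(p)\,\partial_j\partial_t
  -c_I^{jk}(p)\,\partial_j\partial_k\,.
$$
All coefficients are smooth functions of $p\in\R^M$. Each $\Box_I(p)$ is assumed
to be a wave operator, in that the symmetric matrix $c_I^{jk}+b_I^jb_I^k$ is
positive definite. No relation between the different light cones is assumed. We
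write $u[t]=(u(t),\partial_tu(t))$, $\HH^s=H^s\times H^{s-1}$, and
$\HH^\infty=\bigcap_s\HH^s$.

We show that the threshold for local well-posedness in this class is
\begin{equation}\label{sn}
  s_n=\max\Bigl(\frac{2n+7}6\,,\,\frac{n+1}2\Bigr)=
  \begin{cases}
    11/6\,,& n=2\,,\\ 13/6\,,& n=3\,,\\ (n+1)/2\,,& n\ge4\,.
  \end{cases}
\end{equation}

\begin{theorem}\label{t:well}
  Let $s>s_n$. For every system \eqref{system} and every $R>0$ there is $T>0$
  such that all data in $\HH^\infty$ with $\|u[0]\|_{\HH^s}\le R$ have smooth
  solutions on $[-T,T]$. The map $u[0]\mapsto u[\,\cdot\,]$ extends uniquely to
  a continuous map from the ball of radius $R$ in $\HH^s$ into
  $C([-T,T];\HH^s)$. Its values solve \eqref{system} and satisfy
  $$
    \|u[t]\|_{\HH^s}\le C\,\|u[0]\|_{\HH^s}\,,\qquad
    \|u[t]-u'[t]\|_{\HH^\sigma}\le C\,\|u[0]-u'[0]\|_{\HH^\sigma}\,,
  $$
  where $\sigma=\frac34$ if $n=2$, and $\sigma=1$ if $n\ge3$.
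\end{theorem}

We say that a system has \emph{norm inflation} in $\HH^s$ if it has a sequence
of smooth, compactly supported solutions $u_j$ on $[0,1]\times\R^n$ such that
$$
  \|u_j[0]\|_{\HH^s}\to0\,,\qquad \|u_j[t]\|_{\HH^s}\to\infty
  \quad\text{for every }t\in(0,1]\,.
$$

\begin{theorem}\label{t:ill}
  For every $s<s_n$ there is a system \eqref{system} with norm inflation in
  $\HH^s$. If $n\ge4$ this also holds for $s=s_n$.
\end{theorem}

For $n=2,3$ the number of unknowns in our examples grows as $s\to s_n$, and the
endpoint remains open. In a slightly smaller range a fixed system with two
isotropic background speeds is enough.

\begin{theorem}\label{t:two}
  Let $0<c<1$. There is a system \eqref{system}, with each $\Box_I(0)$ equal to
  $\partial_t^2-\Delta$ or $\partial_t^2-c^2\Delta$, which has norm inflation in
  $\HH^s$ for all $s<\frac95$ if $n=2$, for all $s<\frac{21}{10}$ if $n=3$, and
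  for all $s\le\frac{n+1}2$ if $n\ge4$.
\end{theorem}

The classical energy method \cite{HKM} gives well-posedness for
$s>\frac n2+1$. Bahouri--Chemin \cite{BC} and Tataru \cite{Tat1} lowered this
exponent by proving Strichartz estimates with a loss of derivatives for rough
metrics. Tataru \cite{Tat3} then reached $s>\frac{11}6$ for $n=2$, and
$s>\frac{n+1}2+\frac16$ for $n\ge3$. His Strichartz estimates depend only on the
regularity of the metric, so they can be applied to each equation of
\eqref{system} separately. Thus the exponent in Theorem \ref{t:well} is Tataru's
for $n=2,3$, and improves on his by $\frac16$ for $n\ge4$.

For general Lipschitz metrics the loss in these estimates is unavoidable. The
examples of Smith--Sogge \cite{SmSo} and Smith--Tataru \cite{SmTa1} confine a
wave of frequency $\l$ to a tube of radius $\l^{-2/3}$. When all components
share one metric, however, that metric solves its own wave equation.
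Klainerman--Rodnianski \cite{KR} used this to reduce the loss, and Smith--Tataru
\cite{SmTa2} removed it, obtaining $s>\frac74$ for $n=2$ and $s>\frac{n+1}2$ for
$n=3,4,5$; see also Wang \cite{Wa}. Their exponents are sharp for $n=3$ by
Lindblad \cite{Li}, and for $n=2$ by Ohlmann \cite{Oh}. With several speeds less
was known. An--Chen--Yin \cite{ACYin} proved ill-posedness for three-dimensional
elastic waves at the regularity which corresponds to $s=2$ in \eqref{system}.
An--Chen--Yu \cite{ACYu} proved well-posedness just above that level for a
special class of materials, with one additional derivative on the slower wave.
Theorem \ref{t:two} shows that the exponents $\frac74$ and $2$ are not the right
ones for general systems with two speeds. Theorem \ref{t:ill} shows that for the
class \eqref{system}, with $n=2,3$, no part of the loss in \cite{Tat3} can be
recovered.

Our starting point is the work of Koch--Smith--Tataru \cite{KST} on spectral
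clusters for Lipschitz metrics. There a trapped wave competes with a wave
focusing at a point, and lossless estimates are expected whenever the latter is
larger. The same two waves give the two terms in \eqref{sn}. The proofs in
\cite{KST} follow the flow of energy past the time $\l^{-1/3}$ at which wave
packets lose coherence, using first order commutators, and in two dimensions
they add a bilinear estimate on short intervals. We show that first order
commutators alone give a bilinear $L^2$ estimate on the unit interval, which is
lossless up to a logarithm when $n\ge4$. Theorem \ref{t:well} follows with no
parametrix and no bound on $\partial u$ in $L^1L^\infty$. Bilinear estimates were
proposed as a replacement for Strichartz estimates in this problem by
Klainerman--Rodnianski--Tao \cite{KRT}; for recent bilinear estimates with rough
coefficients see Schippa--Tataru \cite{ScTa}. Ours comes from an interaction
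functional, in the spirit of \cite{CKSTT,PV} and of their quasilinear use by
Ifrim--Tataru \cite{IT2}, combined with the Whitney decomposition of
Tao--Vargas--Vega \cite{TVV}.

Theorem \ref{t:ill} is proved for $n=2,3$ by a cascade. A potential well in the
metric traps the explicit pulses of \cite{SmTa1}, and trapped pulses stay larger
than free waves with the same Sobolev norm. We combine finitely many of them
into a sharper well for the next group of unknowns, and repeat. The obstacle is
that a trapped pulse oscillates rapidly in time. We remove the oscillation by
displacing the pulses periodically, which requires only a small change of their
metrics.

Section \ref{s:argument} reduces Theorem \ref{t:well}, and Theorem \ref{t:ill}
for $n=2,3$, to one proposition each. The bilinear estimate, Proposition
\ref{p:bilinear}, is proved in Sections \ref{s:flow} and \ref{s:bilinear}. The
construction of wells, Proposition \ref{p:wells}, is carried out in Section
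\ref{s:pulses}. Section \ref{s:two} proves Theorem \ref{t:two}, which contains
the elementary case $n\ge4$ of Theorem \ref{t:ill}.

\section{The argument}\label{s:argument}

Steps 1--3 below concern well-posedness, and Steps 4--5 concern norm inflation.
Translations, convolutions and Fourier multipliers act in $x$ only. We use a
Littlewood--Paley decomposition $f=\sum_{\l\ge1}f_\l$, $f_\l=P_\l f$, and let
$\tilde P_\l$ be a similar multiplier with $\tilde P_\l P_\l=P_\l$. We set
$K_r(x)=r^{-n}\langle x/r\rangle^{-n-1}$.

\medskip
{\bf Step 1:} {\em Norms adapted to a solution.}
Let $u$ be a solution on $[0,T]$, $T\le1$, with $u[t]\in\HH^\infty$. We write
$L^2$ for $L^2([0,T]\times\R^n)$, and $L^2_x$ for the norm at a fixed time.
Constants may depend on $\|u\|_{L^\infty}$. Define
$$
  \|f\|_Z=\sup_{y\in\R^n}\bigl\|\,|\partial u(\cdot+y)|\,f\,\bigr\|_{L^2}\,.
$$
This seminorm is translation invariant and monotone in $|f|$. Integrating
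$\nabla u$ along a segment gives
\begin{equation}\label{Zdiff}
  \bigl\|\bigl(u(\cdot+y)-u(\cdot+y')\bigr)f\bigr\|_{L^2}\le|y-y'|\,\|f\|_Z\,.
\end{equation}
For a symbol $m(p,\xi)$ let $m(u,D)f(x)=\int\check m(u(t,x),y)f(x-y)\,dy$.
Suppose that $m(p,\l\xi)$ and $m'(p,\l\xi)$ are uniformly smooth and supported in
$|\xi|\lesssim1$. Then $|m(u,D)f|\lesssim K_{1/\l}*|f|$. By \eqref{Zdiff} and
Minkowski's inequality, for any smooth $F$,
\begin{equation}\label{calculus}
  \bigl\|[F(u),m(u,D)]f\bigr\|_{L^2}+
  \bigl\|\bigl(m(u,D)m'(u,D)-(mm')(u,D)\bigr)f\bigr\|_{L^2}
  \lesssim\l^{-1}\|f\|_Z\,.
\end{equation}

Let $\Box$ be the diagonal operator with entries $\Box_I(u)$. For a smooth
$\R^M$-valued function $v$ with $v[t]\in\HH^\infty$ we write
$V_\l=(\l v_\l,\partial v_\l)$, and likewise $U_\l=(\l u_\l,\partial u_\l)$. Set
$$
  \|v\|_\l=\|V_\l\|_{L^\infty L^2}+T^{\frac12}\bigl(\|V_\l\|_Z+\|\Box v_\l\|_{L^2}\bigr)\,,
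  \qquad
  \|v\|_{X^\sigma}^2=\sum_\l\l^{2\sigma-2}\|v\|_\l^2\,.
$$

\begin{pro}\label{p:bilinear}
  Let $\kappa=s_n-1$. If $\nu\le\mu$, then uniformly in $y$,
  \begin{equation}\label{bil}
    \bigl\|\,|V_\nu(\cdot+y)|\,|V'_\mu|\,\bigr\|_{L^2}
    \lesssim\nu^\kappa\log(2\nu)\,\|v\|_\nu\|v'\|_\mu\,.
  \end{equation}
  If $n=2$ and $\l\le\nu\le\mu$, then in addition
  \begin{equation}\label{bil2}
    \bigl\|K_{1/\l}*\bigl(|V_\nu(\cdot+y)|\,|V'_\mu|\bigr)\bigr\|_{L^2}
    \lesssim\nu^{\frac12}\l^{\frac13}\,\|v\|_\nu\|v'\|_\mu\,.
  \end{equation}
  The constants depend on $u$ only through $\|u\|_{L^\infty}$.
\end{pro}

{\bf Step 2:} {\em A priori bounds.}
Fix $0<\delta<\frac1{10}$ with $s\ge s_n+2\delta$. Assume that
$\|u[0]\|_{\HH^s}\le R$, and make the bootstrap assumption $\|u\|_{X^s}\le R_1$.
Since $s>\frac{n+1}2$, we have
$\|u(t)-u(0)\|_{L^\infty}\lesssim T^{1/2}R_1$. Hence
$\|u\|_{L^\infty}\le C(R)$ when $T^{1/2}R_1\le1$. In Steps 2 and 3 implicit
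constants may depend on $R_1$. By \eqref{bil}, for all $\nu$ and $\mu$,
\begin{equation}\label{UV}
  \sup_y\bigl\|\,|U_\nu(\cdot+y)|\,V_\mu\bigr\|_{L^2}\lesssim
  \nu^{-\kappa-2\delta}\min(\nu,\mu)^{\kappa+\delta}\,\|v\|_\mu\,.
\end{equation}
Summing over $\nu$ gives our substitute for a Lipschitz bound on $u$,
\begin{equation}\label{Zbound}
  \|V_\mu\|_Z\lesssim\|v\|_\mu\,.
\end{equation}
The usual energy identity for $\Box_I(u)$ has an error bounded by the integral
of $|\partial u||V_\l|^2+|\Box v_\l||V_\l|$. With \eqref{Zbound} it yields
\begin{equation}\label{energy}
  \|v\|_\l\le C(R)\,\|V_\l(0)\|_{L^2_x}
  +C(R,R_1)\,T^{\frac12}\bigl(\|v\|_\l+\|\Box v_\l\|_{L^2}\bigr)\,.
\end{equation}

We let $G$ and $Q$ denote any expressions of the form $F(u)\partial u$ and
$F(u)(\partial u,\partial u)$, respectively, with $F$ smooth.

\begin{lemma}\label{l:moser}
  Let $\|\cdot\|$ be a translation invariant seminorm which is monotone in $|f|$
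  and satisfies Minkowski's integral inequality. For every $N$,
  $$
    \|G_\l\|\lesssim\sum_\nu\min\bigl(1,\nu/\l\bigr)^N\|U_\nu\|\,,\qquad
    \|Q_\l\|_{L^2}\lesssim\sum_\nu\min\bigl(1,\nu/\l\bigr)^N\|U_\nu\|_Z\,.
  $$
\end{lemma}

\begin{proof}
  We use Meyer's telescoping sum $G=\sum_\nu G^\nu$, where $G^\nu$ is the
  difference of the values of $G$ at $u_{\le\nu}$ and at $u_{<\nu}$, and
  similarly $Q=\sum_\nu Q^\nu$. Bernstein's inequality gives
  $|\nabla^j\partial u_{\le\nu}|\lesssim\nu^{j+1}$. By the mean value theorem and
  Leibniz' rule,
  $$
    |\nabla^jG^\nu|\lesssim\nu^j\,K_{1/\nu}*|U_\nu|\,,\qquad
    |\nabla^jQ^\nu|\lesssim\nu^j\,(K_{1/\nu}*|\partial u|)\,(K_{1/\nu}*|U_\nu|)\,.
  $$
  Use $j=0$ if $\nu\ge\l$, and $j=N$ otherwise.
\end{proof}

Write $\Box v=\tilde\Box v+G\,\partial v$, where
$\tilde\Box v=\partial_t^2v+\nabla\cdot(g(u)\partial v)$ and $g$ collects the
coefficients $b_I$, $c_I$. Then \eqref{system} reads $\tilde\Box u=Q$. We claim
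that
\begin{equation}\label{commute}
  \|\Box v_\l\|_{L^2}\lesssim\|P_\l\tilde\Box v\|_{L^2}
  +\sum_{\mu\gtrsim\l}\frac\l\mu\,\|V_\mu\|_Z
  +\l\,\bigl\|\bigl(\tilde P_\l g(u)\bigr)\,\partial v_{\ll\l}\bigr\|_{L^2}\,.
\end{equation}
Indeed, we must estimate $\nabla\cdot[g(u),P_\l]\partial v_\mu$. The frequencies
$\mu\ll\l$ give the last term. For $\mu\approx\l$ we distribute the derivative
and use \eqref{calculus}. For $\mu\gg\l$ the expression equals
$-\nabla\cdot P_\l[g(u),\tilde P_\mu]\partial v_\mu$, and \eqref{calculus}
applies again. Note that for $\l\gg1$ the function $\l\tilde P_\l g(u)$ is an
average of translates of terms $G_\nu$ with $\nu\approx\l$.

If $v=u$, the last term in \eqref{commute} is
$\lesssim\l\|\tilde P_\l g(u)\|_Z$. Lemma \ref{l:moser} and \eqref{Zbound} thus
give
$$
  \|\Box u_\l\|_{L^2}\lesssim\sum_\nu\min\bigl(1,\nu/\l\bigr)^N\|u\|_\nu\,.
$$
Since $s>1$, we conclude from \eqref{energy} that for $\sigma=s$ and
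$\sigma=s+1$,
$$
  \|u\|_{X^\sigma}\le C(R)\,\|u[0]\|_{\HH^\sigma}+C(R,R_1)\,T^{\frac12}\|u\|_{X^\sigma}\,.
$$
These norms are finite and continuous in $T$, and tend to a quantity comparable
to $\|u[0]\|_{\HH^\sigma}$ as $T\to0$. Choose $R_1$ large depending on $R$, and
then $T$ small. A continuity argument removes the bootstrap assumption and gives
\begin{equation}\label{apriori}
  \|u\|_{X^\sigma}\lesssim\|u[0]\|_{\HH^\sigma}\,,\qquad\sigma=s,\ s+1\,.
\end{equation}
As $s+1>\frac n2+1$, the classical theory \cite{HKM} now shows that the solution
exists and is smooth up to a time $T$ depending only on $R$.

\medskip
{\bf Step 3:} {\em Differences and rough data.}
The linearized equation has the form
$$
  \tilde\Box v=\nabla\cdot(Gv)+G\,\partial v+Qv\,.
$$
Let $\sigma$ be as in Theorem \ref{t:well}, so that $0<\sigma\le\min(1,\kappa)$,
and put $d_\mu=\mu^{\sigma-1}\|v\|_\mu$. We show that the $\ell^2$ norm of
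$\l^{\sigma-1}\|\Box v_\l\|_{L^2}$ is $\lesssim\|v\|_{X^\sigma}$, using
\eqref{commute}.

Sobolev embedding gives $\|Qv\|_{L^\infty L^2}\lesssim\|v\|_{X^\sigma}$. Here we
use $\partial u\in L^{2n}_x$ and $v\in L^{2n/(n-2)}_x$ if $n\ge3$, and
$\partial u\in L^8_x$ and $v\in L^4_x$ if $n=2$. Next consider the middle term of
\eqref{commute}, the terms $\nabla\cdot(Gv_\mu)$ with $\mu\gtrsim\l$, and the
terms $G\,\partial v_\mu$ with $\mu\approx\l$. By \eqref{Zbound} they contribute
at most $\sum_{\mu\gtrsim\l}(\l/\mu)^\sigma d_\mu$.

For the other terms, apply Lemma \ref{l:moser} with the seminorm
$\sup_y\|f(\cdot+y)V_\mu\|_{L^2}$. It shows that \eqref{UV} holds with $G_\nu$ in
place of $U_\nu$. In each term with $\mu\ll\l$, including the last term of
\eqref{commute}, the coefficient has frequency $\approx\l$. Such a term
contributes at most
$$
  \l^{\sigma-1}\,\frac\l\mu\,\l^{-\kappa-2\delta}\mu^{\kappa+\delta}\|v\|_\mu
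  =\l^{-\delta}\,(\mu/\l)^{\kappa+\delta-\sigma}\,d_\mu\,.
$$
It remains to consider $P_\l(G\,\partial v_\mu)$ with $\mu\gg\l$, where $G$ has
frequency $\approx\mu$. For $n\ge3$ the same bound gives the contribution
$\mu^{-\delta}d_\mu$. For $n=2$ we use instead the seminorm
$\sup_y\|K_{1/\l}*(|f(\cdot+y)||V_\mu|)\|_{L^2}$. By Proposition
\ref{p:bilinear} its value at $U_\nu$ is
$\lesssim\nu^{-\delta}(\l/\nu)^{1/3}\|v\|_\mu$ for all $\nu$, and by Lemma
\ref{l:moser} the same holds for $G_\nu$. The contribution is then
$\mu^{-\delta}(\l/\mu)^{1/12}d_\mu$.

All of these contributions are summable as required. After decreasing $T$,
\eqref{energy} gives $\|v\|_{X^\sigma}\lesssim\|v[0]\|_{\HH^\sigma}$.
Differentiating along the segment between two smooth data yields the difference
bound of Theorem \ref{t:well} for smooth solutions.

We pass to rough data by the standard frequency envelope argument \cite{IT1}.
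Given $\|f\|_{\HH^s}\le R$, let $u^{(k)}$ be the solution with data
$f_{\le2^k}$, and let $e_k=\sum_j2^{-|j-k|/2}\|f_{2^j}\|_{\HH^s}$. By
\eqref{apriori} and the difference bound, uniformly in $t$,
$$
  \|u^{(k)}[t]\|_{\HH^{s+1}}\lesssim2^ke_k\,,\qquad
  \|u^{(k+1)}[t]-u^{(k)}[t]\|_{\HH^\sigma}\lesssim2^{-k(s-\sigma)}e_k\,.
$$
The differences are therefore almost orthogonal in $\HH^s$, and $u^{(k)}$
converges to a limit $u$ with
$\|u[t]-u^{(k)}[t]\|_{\HH^s}^2\lesssim\sum_{j\ge k}e_j^2$. The convergence is
uniform for $f$ in a compact set. Each $u^{(k)}\in C([0,T];\HH^s)$ depends
continuously on $f$, by interpolation between $\HH^\sigma$ and $\HH^{s+1}$, and
hence so does $u$. The equation and the bounds pass to the limit. Negative times
are treated in the same way, and Theorem \ref{t:well} follows.

\medskip
{\bf Step 4:} {\em Large gradients on a ray.}
Write $x=(x_1,x')$, and let $\Delta'$ be the Laplacian in $x'$. For $0<c\le1$ set
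$$
  L_c=(\partial_t+\partial_1)^2-c^2\Delta\,,\qquad
  L=L_1=\partial_t^2+2\partial_t\partial_1-\Delta'\,.
$$
These are the wave operators of speeds $c$ and $1$ in a frame moving at unit
speed. The lines $x=\mathrm{const}$ are light rays for $L$.

We call a system \eqref{system} \emph{triangular} if the $I$-th equation is
linear and homogeneous in $u^I$, with coefficients that involve only
$u^1,\dots,u^{I-1}$ and their derivatives, and if the operators $\Box_I(p)$ are
uniformly hyperbolic with bounded coefficients. For such a system all smooth
data have global smooth solutions, and the speed of propagation is bounded.
Complex unknowns are counted as pairs of real ones.

\begin{lemma}\label{l:inflate}
  Suppose that a triangular system has a sequence of smooth solutions $u_j$ on
  $[0,1]\times\R^n$ with $u_j[0]\to0$ in $\HH^s_{\rm loc}$. Suppose that for a
  fixed smooth real function $F$ and points $|y_j|\le1$,
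  $$
    \Theta_j=\inf_{0\le t\le1}\partial_1\bigl(F(u_j)\bigr)(t,y_j)\to\infty\,.
  $$
  Then the system enlarged by $Lw=2\,\partial_1(F(u))\,\partial_1w$ has norm
  inflation in $\HH^{s'}$ for every $s'\le s$.
\end{lemma}

\begin{proof}
  Cut off the data outside a large fixed ball, which does not change $u_j$ for
  $|x|\le2$. Fix $j$. Geometric optics gives solutions
  $w\sim e^{ikx_1}\sum_{l\ge0}k^{-l}a_l(t,x)$ as $k\to\infty$, where
  $\partial_ta_0=\partial_1(F(u_j))\,a_0$. Take $a_0(0,\cdot)$ supported close
  enough to $y_j$. Then, uniformly for $t\in[0,1]$,
  $$
    \lim_{k\to\infty}\frac{\|w[t]\|_{\HH^{s'}}}{\|w[0]\|_{\HH^{s'}}}
    =\frac{\|a_0(t)\|_{L^2_x}}{\|a_0(0)\|_{L^2_x}}\ge e^{t\Theta_j/2}\,.
  $$
  Choose $k$ large, and normalize $\|w[0]\|_{\HH^{s'}}=1/\Theta_j$.
\end{proof}

{\bf Step 5:} {\em A cascade of wells.}
Now let $n\in\{2,3\}$ and $1\le s<s_n$. We consider functions depending on a
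parameter $\rho\to0$, and write $f\equiv f'$ on a set if every derivative of
$f-f'$ is $O(\rho^N)$ there for every $N$, uniformly in $t\in[0,1]$.

\begin{definition}
  A \emph{family} consists of a fixed triangular system and solutions
  $u=u_\rho$ on $[0,1]\times\R^n$, such that $\|u\|_{L^\infty}\to0$,
  $u[0]\to0$ in $\HH^s_{\rm loc}$, and each derivative of $u$ is bounded by a
  power of $1/\rho$. It is \emph{Lipschitz} if $\|\partial u\|_{L^\infty}$ stays
  bounded. It has a \emph{well of exponent} $\beta$ if there are fixed smooth
  functions $F_j$, with $F_j(0)=0$, such that
  $$
    F_j(u)\equiv\rho^{\beta-2}x_j^2\quad\text{on }|x|\le\rho\,,\qquad j=1,\dots,n\,.
  $$
\end{definition}

Since $\|u\|_{L^\infty}\to0$, the coefficients of the system and the functions
$F_j$ need only be specified near $u=0$.

\begin{pro}\label{p:wells}
  {\rm(a)} There is a Lipschitz family with a well of exponent $\frac32$.

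  {\rm(b)} Suppose that some Lipschitz family has a well of exponent
  $\beta\in(1,2)$, and that
  \begin{equation}\label{beta}
    0<\beta'<2\,,\qquad\beta'>s-\frac12-\frac{n-1}{2+\beta}\,.
  \end{equation}
  Then there is a family with a well of exponent $\beta'$, and it is Lipschitz
  if $\beta'>1$.
\end{pro}

The function $\beta+\frac12+\frac{n-1}{2+\beta}$ is increasing for $\beta\ge1$,
and equals $s_n$ at $\beta=1$. Hence (b) allows us to lower $\beta$ by any amount
less than $s_n-s$, provided it stays positive. After finitely many steps, chosen
to avoid the value $1$, we obtain a well of exponent $\beta<1$. At
$x=(\rho/2,0)$ we then have $\partial_1(F_1(u))\equiv\rho^{\beta-1}\to\infty$.
Lemma \ref{l:inflate} gives Theorem \ref{t:ill} for $n=2,3$. \qed

\section{Energy flow}\label{s:flow}

We return to the setting of Step 1. In this section we split a wave into pieces
whose velocities are known to within $\theta$, and show that the energy exchanged
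between the pieces is $O(\theta^{-1})$.

For constant $p$ we have $\Box_I(p)=(\partial_t+ia_I^+(p,D))(\partial_t+ia_I^-(p,D))$,
where
$$
  a_I^\pm(p,\xi)=b_I\cdot\xi\pm\bigl((b_I\cdot\xi)^2+c_I^{jk}\xi_j\xi_k\bigr)^{\frac12}\,.
$$
Let $a$ be one of these symbols. The group velocity
$\omega\mapsto\nabla_\xi a(p,\omega)$ is a bi-Lipschitz map from the unit sphere
onto an ellipsoid, uniformly for $p$ in a bounded set. By a \emph{half-wave of
frequency} $\l$ we mean a function $w$ with spectrum in $|\xi|\approx\l$ such that
\begin{equation}\label{halfwave}
  \|w\|_{L^\infty L^2}+T^{\frac12}\|w\|_Z
  +T^{\frac12}\bigl\|(\partial_t+ia(u,D))w\bigr\|_{L^2}\lesssim1\,.
\end{equation}
In operators, $a$ is always cut off smoothly to a larger annulus
$|\xi|\approx\l$. We allow $u$ in \eqref{halfwave} to be replaced by a translate,
which does not change $Z$.

Let $\theta\in[\l^{-1},1]$ be dyadic, and put $r_0=(\l\theta)^{-1}$. Let $\bar u$
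be the average of $u$ against a compactly supported mollifier at scale $r_0$, and
let $W=K_{r_0}*|\partial u|$. Then $|\partial\bar u|\lesssim W$, and
\begin{equation}\label{tempered}
  W(x')+\frac{|\bar u(x)-\bar u(x')|}{|x-x'|}
  \lesssim\langle(x-x')/r_0\rangle^{n+1}\,W(x)\,.
\end{equation}
By Minkowski's inequality and \eqref{Zdiff},
\begin{equation}\label{WZ}
  \|Wf\|_{L^2}+r_0^{-1}\|(u-\bar u)f\|_{L^2}\lesssim\|f\|_Z\,.
\end{equation}
Set $A=a(\bar u,D)$. Since $\l r_0=\theta^{-1}$, it follows that
\begin{equation}\label{smoothed}
  \|Ww\|_{L^1L^2}\lesssim1\,,\qquad\|(\partial_t+iA)w\|_{L^1L^2}\lesssim\theta^{-1}\,.
\end{equation}

In any dimension, let $\phi$ denote the $100n$-fold convolution power of the
indicator function of the unit cube. Then $\phi\ge0$ and
$\sum_k\phi(\cdot-k)=1$, the sum being over the integer lattice. Moreover $\phi$
satisfies a finite refinement relation
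\begin{equation}\label{refine}
  \phi(z)=\sum_j\gamma_j\,\phi(2z-j)\,,\qquad\gamma_j\ge0\,,\qquad
  \sum_k\gamma_{j-2k}=1\quad\text{for every }j\,.
\end{equation}
For each $k\in\Z^n$ such that the support of $\phi(\cdot/\theta-k)$ meets the
unit sphere, choose a point $\omega_k$ of the intersection, and set
$$
  w_k=\phi\bigl(\theta^{-1}D/|D|-k\bigr)w\,,\qquad\bw=(w_k)_k\,.
$$
Thus $w=\sum w_k$. We write $|\bw|$ for the $\ell^2$ norm. The spectrum of $w_k$
lies in a box of size $\l\times(\l\theta)^{n-1}$, so for every $N$,
\begin{equation}\label{bernstein}
  |w_k(y)|^2\lesssim\l^n\theta^{n-1}\int\langle(x-y)/r_0\rangle^{-N}|w_k(x)|^2\,dx\,.
\end{equation}

\begin{lemma}\label{l:sectors}
  We have $\|\bw\|_{L^\infty L^2}+\|W\bw\|_{L^1L^2}\lesssim1$, and
  $$
    \|(\partial_t+iA)\bw\|_{L^1L^2}\lesssim\theta^{-1}\,,\qquad
    T^{\frac12}\|\bw\|_Z\lesssim\theta^{-\frac12}\,.
  $$
\end{lemma}

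\begin{proof}
  Write $\bw=\bS w$, where the $\ell^2$-valued multiplier $\bS$ includes a cutoff
  to $|\xi|\approx\l$. The derivatives of order $j\le20n$ of its symbol are
  $O(r_0^j)$ in $\ell^2$. Hence the $j$-fold commutators of $\bS$ with $x/r_0$
  are bounded on $L^2_x$, and for cubes $B,B'$ of side $r_0$,
  $$
    \|1_B\,\bS\,1_{B'}\|_{L^2_x\to L^2_x}
    \lesssim\langle\operatorname{dist}(B,B')/r_0\rangle^{-20n}\,.
  $$
  By \eqref{tempered} and Schur's test, $\|W\bS f\|_{L^2_x}\lesssim\|Wf\|_{L^2_x}$.
  Likewise, if $|\nabla h|\le W$, then subtracting from $h$ its value at the
  center of $B'$ gives
  $$
    \|[h,\bS]f\|_{L^2_x}\lesssim r_0\,\|Wf\|_{L^2_x}\,.
  $$
  Now $Af=\int\check a(\bar u,y)f(\cdot-y)\,dy$, and
  $|\nabla_x\check a(\bar u,y)|\lesssim\l^{n+1}\langle\l y\rangle^{-N}W$.
  Therefore $\|[A,\bS]w\|_{L^2_x}\lesssim\l r_0\|Ww\|_{L^2_x}$. With
  \eqref{smoothed}, this proves all but the last estimate.

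  Schur's test also bounds $\bS$ on $L^2_x$ with the weight
  $\langle(x-y)/r_0\rangle^{-n-1}$. Summing \eqref{bernstein} over $k$ then gives
  $|\bw|^2\lesssim\theta^{-1}K_{r_0}*|w|^2$, and the last estimate follows.
\end{proof}

We next localize the values of the coefficients. For $m\in\Z^M$ let
$\chi_m=\phi(\bar u/\theta-m)$. To $\alpha=(m,k)$ we associate the energy density
and the constant velocity
$$
  E_\alpha=\chi_m|w_k|^2\,,\qquad\vel_\alpha=\nabla_\xi a(\theta m,\omega_k)\,.
$$
Then $\sum_\alpha E_\alpha=|\bw|^2$, and
\begin{equation}\label{chi}
  \sum_m|\partial_t\chi_m|\lesssim\theta^{-1}W\,,\qquad
  \sum_m|\chi_m(x)-\chi_m(x')|\lesssim\theta^{-1}|\bar u(x)-\bar u(x')|\,.
\end{equation}

\begin{lemma}\label{l:flow}
  Let $r\ge r_0$. There are a constant $C_0\lesssim1$ and functions
  $\epsilon_\alpha(t)\ge0$ with
  $\sum_\alpha\int_0^T\epsilon_\alpha\,dt\lesssim\theta^{-1}$, such that the
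  following holds. If $e$ is a unit vector, $y\in\R^n$,
  $\varphi(x)=\arctan(e\cdot(x-y)/r)$, and $\psi=e\cdot\nabla\varphi$, then
  $$
    \Bigl|\,\frac d{dt}\int\varphi\,E_\alpha\,dx
    -e\cdot\vel_\alpha\int\psi\,E_\alpha\,dx\,\Bigr|
    \le C_0\,\theta\int\psi\,E_\alpha\,dx+\epsilon_\alpha(t)\,.
  $$
\end{lemma}

\begin{proof}
  Let $f_k=(\partial_t+iA)w_k$. The time derivative equals
  \begin{multline*}
    \int\varphi\,(\partial_t\chi_m)|w_k|^2\,dx
    +2\operatorname{Re}\langle\varphi\chi_mf_k,w_k\rangle
    +\bigl\langle i\bigl((A^*-A)\chi_m+[A,\chi_m]\bigr)\varphi w_k,w_k\bigr\rangle\\
    +\langle i\chi_m[A,\varphi]w_k,w_k\rangle\,.
  \end{multline*}
  In the first three terms we take absolute values of all functions and kernels,
  and use $|\varphi|\le2$. The results do not depend on $e$ or $y$, and we include
  them in $\epsilon_\alpha$. As $a$ is real, $A^*-A$ has kernel
  $\check a(\bar u(x'),x-x')-\check a(\bar u(x),x-x')$. By \eqref{tempered} and
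  \eqref{chi}, the absolute values of the kernels in the third term have sum
  over $m$ bounded by $\theta^{-1}W(x)K_{1/\l}(x-x')$. The sum over $\alpha$ of
  the three terms is thus bounded by
  $$
    \bigl(\theta^{-1}\|W\bw\|_{L^2_x}+\|(\partial_t+iA)\bw\|_{L^2_x}\bigr)\|\bw\|_{L^2_x}\,,
  $$
  whose integral is $O(\theta^{-1})$ by Lemma \ref{l:sectors}.

  For the last term, note that $0<\psi\le r^{-1}$, that
  $\psi(x')\lesssim\langle(x-x')/r\rangle^2\psi(x)$, and that
  $$
    \varphi(x')-\varphi(x)=\psi(x)\,e\cdot(x'-x)
    +O\bigl(\psi(x)\,r^{-1}|x-x'|^2\langle(x-x')/r\rangle^2\bigr)\,.
  $$
  The linear part contributes $\psi\,e\cdot\nabla_\xi a(\bar u,D)w_k$ to
  $i[A,\varphi]w_k$. The remainder contributes a kernel at scale $1/\l$ with mass
  $\lesssim(\l r)^{-1}\psi\le\theta\psi$. If $\chi_m(x)\ne0$, then by homogeneity
  the symbol $\nabla_\xi a(\bar u(x),\xi)-\vel_\alpha$ agrees on the spectrum of
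  $w_k$ with $\theta$ times a bump function adapted to a box of size
  $\l\times(\l\theta)^{n-1}$. Hence, on the support of $\chi_m$,
  $$
    \bigl|\,i[A,\varphi]w_k-(e\cdot\vel_\alpha)\,\psi\,w_k\bigr|
    \lesssim\theta\,\psi\,(H_k*|w_k|)\,,
  $$
  where $H_k\ge0$ does not depend on $e$ or $y$, and
  $\int\langle x/r_0\rangle^NH_k\,dx\lesssim1$ for every $N$. Finally, using
  $2|w_k(x)||w_k(x')|\le|w_k(x)|^2+|w_k(x')|^2$,
  \begin{multline*}
    \theta\int\chi_m\,\psi\,|w_k|\,(H_k*|w_k|)\,dx\lesssim\theta\int\psi\,E_\alpha\,dx\\
    +\frac\theta r\iint H_k(x-x')\,|\chi_m(x)-\chi_m(x')|\,|w_k(x')|^2\,dx\,dx'\,.
  \end{multline*}
  By \eqref{tempered} and \eqref{chi}, the sum over $\alpha$ of the last term is
  $\lesssim\int W|\bw|^2dx$, so it too may be included in $\epsilon_\alpha$.
\end{proof}

\section{Bilinear $L^2$ estimates}\label{s:bilinear}

This section proves Proposition \ref{p:bilinear}. We normalize
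$\|v\|_\nu=\|v'\|_\mu=1$. The case $\nu\lesssim1$ follows from Bernstein's
inequality, so we assume that $\nu$ is large.

We first pass to half-waves. For the $I$-th component of $v_\nu$, with the index
suppressed, put
$$
  w^\pm=\tilde P_\nu\bigl(\partial_tv_\nu+ia^\mp(u,D)v_\nu\bigr)\,.
$$
By \eqref{calculus}, $(\partial_t+ia^\pm(u,D))w^\pm-\Box v_\nu$ has $L^2$ norm
$\lesssim\|V_\nu\|_Z$. Thus $w^\pm$ are half-waves of frequency $\nu$. Since
$a^+-a^-\approx|\xi|$, there are symbols $m^\pm$ as in \eqref{calculus} such that
$$
  V_\nu=\sum_\pm\tilde P_\nu\,m^\pm(u,D)w^\pm+\mathcal R\,,\qquad
  \|\mathcal R\|_{L^1L^2}\lesssim\nu^{-1}\,,\quad\|\mathcal R\|_{L^\infty L^2}\lesssim1\,.
$$
In particular $\|\mathcal R\|_{L^2}\lesssim\nu^{-1/2}$. Decompose $V'_\mu$ in the
same way. Every product containing a remainder has $L^2$ norm
$\lesssim\nu^{(n-1)/2}$, by Bernstein's inequality for the factor of frequency
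$\nu$. The main terms are dominated by averages of translates of $|w^\pm|$. It
therefore suffices to prove \eqref{bil} and \eqref{bil2} for $|ww'|$, where $w$
and $w'$ are half-waves of frequencies $\nu$ and $\mu$. Their symbols $a,a'$ are
evaluated at two translates of the solution, which we denote by $u,u'$. Objects
from Section \ref{s:flow} that belong to $w'$ carry a prime.

Let $C_1$ be a large constant. At a given point $(t,y)$, and for a given dyadic
$\theta$, write $\vel_k=\nabla_\xi a(u(t,y),\omega_k)$ and
$\vel'_l=\nabla_\xi a'(u'(t,y),\omega_l)$, and define
$$
  S_\theta(t,y)^2=\sum_{|\vel_k-\vel'_l|\ge2C_1\theta}|w_k|^2\,|w'_l|^2\,.
$$

\begin{lemma}\label{l:whitney}
  For any dyadic $\theta_*\in[\nu^{-1},1]$ we have pointwise
  $$
    |ww'|\lesssim\sum_{\theta_*\le\theta<1}S_\theta+|\bw|\,|\bw'|\,,
  $$
  where $\bw$ and $\bw'$ are formed at the scale $\theta_*$.
\end{lemma}

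\begin{proof}
  Let $B_\theta$ be the sum of $w_kw'_l$ over $|\vel_k-\vel'_l|\le3C_1\theta$, at
  scale $\theta$. Then $B_1=ww'$. Since the velocity maps are bi-Lipschitz, a ball
  of radius $O(\theta)$ contains $O(1)$ of the $\vel_k$ and $O(1)$ of the
  $\vel'_l$. Schur's test gives $|B_{\theta_*}|\lesssim|\bw||\bw'|$.

  Use \eqref{refine} to express $B_{2\theta}$ through the pieces at scale
  $\theta$. The velocity of a piece differs from those of its parents by
  $O(\theta)$. So, for $C_1$ large,
  $$
    B_{2\theta}-B_\theta=\sum_{k,l}c_{kl}\,w_kw'_l\,,
  $$
  where $|c_{kl}|\le1$, and $c_{kl}=0$ unless
  $3C_1\theta\le|\vel_k-\vel'_l|\le7C_1\theta$. Divide $\R^n$ into cubes of
  diameter $\theta$, and color them with $O(1)$ colors so that distinct cubes of
  one color are at least $10C_1\theta$ apart. Let $\mathcal K$ be the set of $k$
  for which $\vel_k$ has a given color, and $\mathcal L$ the set of $l$ with
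  $c_{kl}\ne0$ for some $k\in\mathcal K$. Then
  $|\vel_k-\vel'_l|\ge2C_1\theta$ for \emph{every}
  $(k,l)\in\mathcal K\times\mathcal L$. By Schur's test this color contributes at
  most
  $$
    \Bigl(\sum_{k\in\mathcal K}|w_k|^2\Bigr)^{\frac12}
    \Bigl(\sum_{l\in\mathcal L}|w'_l|^2\Bigr)^{\frac12}\le S_\theta\,,
  $$
  up to a constant. Summing over the colors and over $\theta$ completes the proof.
\end{proof}

\begin{lemma}\label{l:transverse}
  If $\nu^{-1}\le\theta\le1$, then
  $\|S_\theta\|_{L^2}^2\lesssim\nu^{n-1}\theta^{n-4}$.
\end{lemma}

\begin{proof}
  Let $r=(\nu\theta)^{-1}$, so that $r=r_0\ge r_0'$. Let $\sum^*$ denote the sum
  over pairs $(\alpha,\alpha')$ with $|\vel_\alpha-\vel'_{\alpha'}|\ge C_1\theta$.
  For such a pair let $e$ be the direction of $\vel_\alpha-\vel'_{\alpha'}$, and
  consider
  $$
    \mathcal M(t)=\iint\arctan\bigl(e\cdot(x-y)/r\bigr)\,
    E_\alpha(t,x)\,E'_{\alpha'}(t,y)\,dx\,dy\,.
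  $$
  Apply Lemma \ref{l:flow} in $x$ and in $y$. If $C_1\ge2C_0+1$, we obtain
  $$
    \frac\theta r\iint\frac{E_\alpha(x)\,E'_{\alpha'}(y)}{\langle(x-y)/r\rangle^2}\,dx\,dy
    \le\frac{d\mathcal M}{dt}+\epsilon_\alpha\int E'_{\alpha'}\,dy
    +\epsilon'_{\alpha'}\int E_\alpha\,dx\,.
  $$
  The total energies $\sum\int E_\alpha$ and $\sum\int E'_{\alpha'}$ are bounded
  at each time. Summing over pairs and integrating in $t$ gives
  \begin{equation}\label{morawetz}
    {\sum}^*\iiint\frac{E_\alpha(x)\,E'_{\alpha'}(y)}{\langle(x-y)/r\rangle^2}\,dx\,dy\,dt
    \lesssim r\,\theta^{-2}\,.
  \end{equation}

  Now let $(k,l)$ be a pair in the sum defining $S_\theta(t,y)$. For every $x$,
  \begin{equation}\label{insert}
    1\le{\sum_{m,m'}}^*\chi_m(x)\,\chi'_{m'}(y)
    +\theta^{-1}\bigl(|\bar u(x)-u(y)|+|\bar u'(y)-u'(y)|\bigr)\,,
  \end{equation}
  where $\alpha=(m,k)$ and $\alpha'=(m',l)$. Indeed, if the last term is less
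  than $1$, then all $m,m'$ with $\chi_m(x)\chi'_{m'}(y)\ne0$ satisfy
  $|\vel_\alpha-\vel_k|+|\vel'_{\alpha'}-\vel'_l|\le C_1\theta$, and the sum equals
  $1$. By \eqref{tempered}, the last term is
  $\lesssim\theta^{-1}\langle(x-y)/r\rangle^{n+2}h(y)$, where
  $$
    h=rW+|u-\bar u|+|u'-\bar u'|\,.
  $$
  We bound $|w_k(y)|^2$ by \eqref{bernstein}, and insert \eqref{insert} in the
  integral. With \eqref{morawetz}, this gives
  $$
    \|S_\theta\|_{L^2}^2\lesssim\nu^n\theta^{n-1}
    \Bigl(r\,\theta^{-2}+\theta^{-1}\iint h\,|\bw'|^2\,dy\,dt\Bigr)\,.
  $$
  By \eqref{WZ} and Lemma \ref{l:sectors}, the last integral is
  $\lesssim rT^{1/2}\|\bw'\|_Z\lesssim r\theta^{-1/2}$. The total is thus
  $\lesssim\nu^n\theta^{n-1}r\theta^{-2}=\nu^{n-1}\theta^{n-4}$.
\end{proof}

To prove \eqref{bil}, take $\theta_*\approx\nu^{-1/3}$. By \eqref{bernstein},
$\|\,|\bw||\bw'|\,\|_{L^2}^2\lesssim\nu^n\theta_*^{n-1}\approx\nu^{n-1}\theta_*^{n-4}$.
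The two lemmas give
$$
  \|ww'\|_{L^2}\lesssim\nu^{\frac{n-1}2}\sum_{\theta_*\le\theta\le1}\theta^{\frac{n-4}2}
  \lesssim\nu^{\max(\frac{n-1}2,\frac{2n+1}6)}\log(2\nu)\,,
$$
and this exponent is $\kappa$.

To prove \eqref{bil2}, let $n=2$ and take $\theta_*\approx\l^{-1/3}$. The terms
$S_\theta$ contribute $\nu^{1/2}\l^{1/3}$. We treat the remaining term by duality
at a fixed time. In coordinates with $\omega_k=(1,0)$, the inequalities of Young
and Bernstein give
$$
  \|(K_{1/\l}*f)\,w_k\|_{L^2_x}\le
  \|K_{1/\l}*f\|_{L^2_{x_2}L^\infty_{x_1}}\|w_k\|_{L^\infty_{x_2}L^2_{x_1}}
  \lesssim(\l\nu\theta_*)^{\frac12}\|f\|_{L^2_x}\|w_k\|_{L^2_x}\,.
$$
Summing the squares over $k$, we find
$\|K_{1/\l}*(|\bw||\bw'|)\|_{L^2_x}\lesssim(\l\nu\theta_*)^{1/2}\approx\nu^{1/2}\l^{1/3}$.
\qed

\section{Trapped pulses}\label{s:pulses}

This section proves Proposition \ref{p:wells}. As in Step 5, $n\in\{2,3\}$ and
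$1\le s<s_n$, so that $s-\frac{n-1}2<\frac43$.

The first well comes from a slow wave whose focus travels at unit speed, known in
acoustics as an X-wave \cite{LG}. Let $0<c<1$. For functions independent of $t$,
the equation $L_cU=0$ becomes
\begin{equation}\label{static}
  (1-c^2)\,\partial_1^2U=c^2\Delta'U\,,
\end{equation}
a wave equation in which $x_1$ plays the role of time. Solve it with
$\partial_1U(0,x')=0$, and with $U(0,x')\in C_c^\infty$ equal to $|x'|^2$ on a
large ball. By finite speed of propagation,
\begin{equation}\label{xwave}
  U=|x'|^2+\gamma_c\,x_1^2\quad\text{for }|x|\le1\,,\qquad
  \gamma_c=\frac{(n-1)c^2}{1-c^2}\,.
\end{equation}
Each derivative of $U$ is bounded in $L^\infty_{x'}\cap L^2_{x'}$, uniformly in
$x_1$. Hence $\rho^\beta U(x/\rho)$ has local $H^s$ norms
$O(\rho^{\beta-s+(n-1)/2})$, and it is a Lipschitz family whenever
$\beta\ge\frac43$. Using two values of $c$ and subtracting, we obtain
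$\rho^{\beta-2}x_1^2$ on $|x|\le\rho$. Repeating this with the coordinates
permuted proves part (a).

Part (b) rests on the next lemma, in which $\beta\in(1,2)$ and
$$
  \Omega=\rho^{\frac\beta2-1}\,,\qquad
  \mathcal B=\bigl\{x:\,(\Omega\rho^2)^{-2}x_1^2+\rho^{-2}|x'|^2\le1\bigr\}
  \subset\{|x|\le\rho\}\,.
$$

\begin{lemma}\label{l:pulse}
  There is an analytic function $H$ of $(x_1^2,|x'|^2)$, defined near $0$, with
  $H=x_1^2+O(|x|^4)$ and the following property. Let $u$ be a Lipschitz family,
  and let $\Phi=F(u)$, with $F$ fixed and smooth and $F(0)=0$, satisfy
  $\Phi\equiv\Omega^2|x'|^2$ on $\mathcal B$. Let $\beta'$ satisfy \eqref{beta}.
  Then the family can be enlarged so that a fixed linear combination $Y$ of the
  new unknowns satisfies
  \begin{equation}\label{Y}
    Y\equiv(\rho')^{\beta'-2}\,\Omega^{-2}H(\Omega x)\quad\text{on }|x|\le\rho'\,,
  \end{equation}
  where $\rho'\le\rho$ is a power of $\rho$. The enlarged family is Lipschitz if
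  $\beta'>1$. The new equations depend only on $F$, and their wave operators
  equal $L$ when all unknowns vanish.
\end{lemma}

\begin{proof}
  For a small $\eta>0$, set
  $$
    \l=\rho^{-1-\frac\beta2-\eta}\,,\qquad\rho'=\l^{-1-\eta}\,,\qquad
    \varepsilon=\l^{-3}(\rho')^{\beta'-3}=\l^{-\beta'+\eta(3-\beta')}\,.
  $$
  Then $\l\Omega\rho^2=\rho^{-\eta}$. Also $1\le\Omega\le\l^{1/3}$, since
  $1<\beta<2$.

  \emph{The pulse.} In the coordinates $\tau=t-x_1/2$, $z=x_1$, $x'$, we have
  $L=2\partial_\tau\partial_z-\Delta'$. Put
  $$
    \zeta=z+\tfrac i2\,\Omega\,|x'|^2\,,\qquad\omega=\tfrac{n-1}2\,\Omega\,.
  $$
  If $f$ is holomorphic in the upper half plane and smooth up to the boundary,
  then $\Delta'f(\zeta)=2i\omega f'(\zeta)-\Omega^2|x'|^2f''(\zeta)$. Hence
  \begin{equation}\label{exact}
    \bigl(2\partial_\tau\partial_z-\Delta'-\Omega^2|x'|^2\partial_z^2\bigr)
    \bigl(e^{i\omega\tau}f(\l\zeta)\bigr)=0\,.
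  \end{equation}
  These are the pulses of \cite{SmTa1}. We choose
  $$
    f(\zeta)=\frac{\zeta^3}{1+\exp(h-1/h)}\,,\qquad h=(-i\zeta)^{\frac12}\,,\quad
    |\arg h|\le\frac\pi4\,.
  $$
  The denominator does not vanish, because $h-1/h$ is imaginary only if $|h|=1$,
  and then $|h-1/h|\le\sqrt2<\pi$. In the closed half plane, $f$ and its
  derivatives decrease rapidly at infinity, and $f-\zeta^3$ vanishes to infinite
  order at $0$.

  \emph{The displacement.} The function
  $$
    J(x)=(1+ix_1)^{-\frac{n-1}2}\exp\Bigl(-\frac{|x'|^2}{2(1+ix_1)}\Bigr)
  $$
  solves $2i\partial_1J+\Delta'J=0$. Each of its derivatives is bounded in
  $L^\infty_{x'}\cap L^2_{x'}$ uniformly in $x_1$, as the Fourier transform in
  $x'$ shows. Thus $\Psi=\rho'e^{-i\omega\tau}J(\omega x)$ solves $L\Psi=0$. We
  adjoin the components of $\partial\Psi$ as new unknowns, each with the operator
  $L$. They have size $O(\rho'\Omega)$, gradient $O(\rho'\Omega^2)$, and local
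  $\HH^s$ norms $O(\rho'\Omega^{1+s-(n-1)/2})$. All three quantities are
  $\lesssim\rho'\Omega^3\le\l^{-\eta}$, so we still have a Lipschitz family.

  Let $d$ be one of the eight real functions $j\operatorname{Re}\Psi$ and
  $j\operatorname{Im}\Psi$, with $j=\pm1,\pm2$. The coordinate vector fields of
  $(\tau,z+d,x')$ are
  $$
    X_z=(1+\partial_zd)^{-1}\partial_z\,,\qquad
    X_\tau=\partial_\tau-(\partial_\tau d)X_z\,,\qquad
    X_j=\partial_j-(\partial_jd)X_z\quad(j\ge2)\,.
  $$
  For each $d$ we adjoin an unknown $v_d$ with the equation
  \begin{equation}\label{vd}
    \Bigl(2X_\tau X_z-\sum_{j\ge2}X_j^2-\Phi X_z^2\Bigr)v_d=0\,.
  \end{equation}
  The second order coefficients are fixed smooth functions of
  $(\Phi,\partial\Psi)$, and reduce to those of $L$ at $0$. The first order
  coefficients are such functions multiplied by first derivatives of the unknowns
  $\partial\Psi$. After division by the coefficient of $\partial_t^2$, equation
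  \eqref{vd} therefore has the form \eqref{system}, and the system remains
  triangular.

  \emph{The displaced pulses.} By \eqref{exact}, the function
  $$
    \tilde v_d=\varepsilon\,e^{i\omega\tau}f\bigl(\l(\zeta+d)\bigr)
  $$
  solves \eqref{vd} exactly when $\Phi$ is replaced by $\Omega^2|x'|^2$. We have
  $|\l d|\lesssim\l^{-\eta}$, and $|\l\zeta|\gtrsim\rho^{-\eta}$ outside
  $\frac12\mathcal B$. Let $\chi(x)$ be a cutoff adapted to $\mathcal B$ and equal
  to $1$ on $\frac12\mathcal B$. Then $\chi\tilde v_d$ solves \eqref{vd} up to a
  compactly supported error $\equiv0$. Let $v_d$ be the solution of \eqref{vd}
  with the same data as $\chi\tilde v_d$.

  Equation \eqref{vd} has uniformly Lipschitz second order coefficients and
  bounded first order coefficients, so its energy estimate holds uniformly in
  $\rho$. After $k$ spatial differentiations, the terms of order $k+1$ still have
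  bounded coefficients, while those of lower order have coefficients bounded by
  powers of $1/\rho$. Induction on $k$, together with the equation for the time
  derivatives, gives $v_d\equiv\chi\tilde v_d$ on $\R^n$.

  Derivatives of order $k$ of $\chi\tilde v_d$ are
  $O(\varepsilon\l^k\langle\l x_1\rangle^{-1})$, and are supported in
  $|x'|\le\rho$. It follows that
  $$
    \|v_d\|_{L^\infty}\lesssim\varepsilon\,,\qquad
    \|\partial v_d\|_{L^\infty}\lesssim\varepsilon\l\,,\qquad
    \|v_d[0]\|_{\HH^s}\lesssim\varepsilon\l^{s-\frac12}\rho^{\frac{n-1}2}
    =\varepsilon\l^{s-\frac12-\frac{n-1}{2+\beta+2\eta}}\,.
  $$
  By \eqref{beta}, for $\eta$ small the first and last of these tend to $0$. So
  does the second if $\beta'>1$. Thus the enlarged collection is a family, and it
  is Lipschitz if $\beta'>1$.

  \emph{Removal of the oscillation.} On $|x|\le\rho'$ we have $\chi=1$ and
  $|\l(\zeta+d)|\lesssim\l^{-\eta}$, so
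  $v_d\equiv\varepsilon\l^3e^{i\omega\tau}(\zeta+d)^3$. Consequently, for
  $d=\operatorname{Re}\Psi$ and for $d=\operatorname{Im}\Psi$,
  $$
    8(v_d-v_{-d})-(v_{2d}-v_{-2d})\equiv36\,\varepsilon\l^3e^{i\omega\tau}\zeta^2\,d\,.
  $$
  A fixed complex linear combination of the $v_d$ is therefore
  $$
    \equiv\varepsilon\l^3e^{i\omega\tau}\zeta^2\,\Psi=(\rho')^{\beta'-2}\,\zeta^2J(\omega x)\,,
  $$
  which does not depend on $t$. Let $Y$ be the real part of this combination.
  Then \eqref{Y} holds with
  $$
    H(x)=\operatorname{Re}\Bigl[\bigl(x_1+\tfrac i2|x'|^2\bigr)^2
    J\bigl(\tfrac{n-1}2\,x\bigr)\Bigr]\,.
  $$
  Replacing $x_1$ by $-x_1$ conjugates the bracket. Hence $H$ is an analytic
  function of $(x_1^2,|x'|^2)$, and $H=x_1^2+O(|x|^4)$.
\end{proof}

We now prove part (b). Apply Lemma \ref{l:pulse} with
$\Phi=\sum_{j\ge2}F_j(u)$, and repeat with each $x_j$ in the role of $x_1$, using
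the same $\eta$. This gives functions $Y_1,\dots,Y_n$. Consider the vectors
$$
  y=(\Omega^2x_j^2)_{j=1}^n\,,\qquad y'=\bigl((\rho')^{\beta'-2}x_j^2\bigr)_{j=1}^n\,.
$$
By the form of $H$, there is a fixed analytic matrix function $\mathcal A$, with
$\mathcal A(0)$ the identity, such that $(Y_j)\equiv\mathcal A(y)\,y'$ on
$|x|\le\rho'$. On this set $y\equiv(F_j(u))$, and therefore
$$
  y'\equiv\mathcal A\bigl(F_1(u),\dots,F_n(u)\bigr)^{-1}(Y_j)_{j=1}^n\,.
$$
The right hand side is a fixed smooth function of the unknowns which vanishes at
$0$. Taking $\rho'$ as the new parameter, we have a well of exponent $\beta'$.
\qed

\section{Results for two speeds}\label{s:two}

We conclude with the proof of Theorem \ref{t:two}. The change of variables
$x_1\mapsto x_1-t$ turns $L_c$ into $\partial_t^2-c^2\Delta$. It preserves the
form of \eqref{system}, and preserves the $\HH^s$ norms up to constants. So it
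suffices to find a system with each $\Box_I(0)$ equal to $L$ or $L_c$.

First let $n\ge4$. Since $H^{(n-1)/2}(\R^{n-1})$ does not embed in $L^\infty$,
there are real functions $g_j\in C_c^\infty(\R^{n-1})$ which tend to $0$ in that
space while $g_j(0)\to\infty$. Let $u_j(x)$ solve \eqref{static} with
$u_j(0,x')=0$ and $\partial_1u_j(0,x')=g_j$. Then $L_cu_j=0$, and the energy
estimates for \eqref{static} show that $u_j\to0$ in
$H^{(n+1)/2}_{\rm loc}(\R^n)$. As $\partial_1u_j(0)=g_j(0)$, Lemma
\ref{l:inflate} gives norm inflation for the system
$$
  L_cu=0\,,\qquad Lw=2\,\partial_1u\,\partial_1w
$$
for every $s\le\frac{n+1}2$. This also completes the proof of Theorem
\ref{t:ill}.

Now let $n\in\{2,3\}$ and $1\le s<\frac32+\frac3{10}(n-1)$. The upper limit is
$\frac95$ for $n=2$, and $\frac{21}{10}$ for $n=3$. Take $\beta=\frac43$, so that
$\Omega=\rho^{-1/3}$ and $\Omega\rho^2=\rho^{5/3}$. With $U$ as in \eqref{xwave},
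and $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, put
$$
  u^1=\rho^{\frac43}\,U(x/\rho)\,,\qquad u^2=\Omega^2x_1^2\,\chi(\rho^{-\frac53}x_1)\,.
$$
Then $L_cu^1=0$ and $Lu^2=0$. The function $u^2$ has gradient $O(\rho)$ and local
$H^s$ norms $O(\rho^{\frac53(\frac{21}{10}-s)})$, so $(u^1,u^2)$ is a Lipschitz
family. By \eqref{xwave}, $\Phi=u^1-\gamma_cu^2$ equals $\Omega^2|x'|^2$ on
$\mathcal B$.

Our restriction on $s$ allows us to choose $\beta'<1$ in \eqref{beta}. Lemma
\ref{l:pulse} then enlarges the family by equations that do not depend on $s$. By
\eqref{Y}, at $x=(\rho'/2,0)$ we have, uniformly in $t\in[0,1]$,
$$
  \partial_1Y=(1+o(1))\,(\rho')^{\beta'-1}\to\infty\,.
$$
An application of Lemma \ref{l:inflate} completes the proof. \qed

\end{document}
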